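\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\supp{\mathop{\rm supp}}
\def\arsinh{\mathop{\rm arsinh}}
\def\vol{{\rm vol}}
\def\U{{\rm U}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\M{{\bf M}}
\def\d{{\rm d}}
\def\pd{\partial}
\def\w{\wedge}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\epsilon}
\def\vp{\varphi}
\def\ha{{\textstyle\frac12}}
\def\HL{C_{\rm HL}}
\begin{document}
\title{The count of nonsingular special Lagrangian\\
homology 3-spheres depends on the K\"ahler form}
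\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

An {\it almost Calabi--Yau\/ $3$-fold\/} is a compact K\"ahler 3-fold $(M,J,\om)$ with a nowhere vanishing holomorphic 3-form $\Om$. A {\it special Lagrangian\/ $3$-fold (SL\/ $3$-fold)} in $M$ is a real 3-dimensional submanifold on which $\om$ and $\Im\Om$ vanish. If it is compact and connected with $b^1=0$, we call it an {\it SL homology sphere}. By McLean \cite{McLe}, SL homology spheres are rigid and survive small changes of $\om$. It is therefore natural to count them.

Joyce \cite{JoCount} conjectured that counting the SL homology spheres $N$ in a given homology class, with weight $|H_1(N,\Z)|$, yields a number independent of the K\"ahler form. The count can change only when some $N$ becomes singular, and the conjecture is one of the two motivations given in \cite{JoI} for the theory of conical singularities. The evidence for it is an analysis of two degenerations, occurring on real hypersurfaces in the K\"ahler cone and in the complex moduli space respectively. The weight $|H_1(N,\Z)|$ behaves correctly across both; see also \cite{JoV}.

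We shall prove that the last SL homology sphere in a class can disappear while the complex structure and the K\"ahler class stay fixed.

\begin{thm}
There exist a smooth quintic $3$-fold\/ $(M,J)$ with holomorphic volume form $\Om$, a primitive class $\delta\in H_3(M,\Z)$ with\/ $\int_\delta\Om>0$, and cohomologous K\"ahler forms $\om_0,\om_1$ on $M$ with the following properties.
\begin{itemize}
\item[{\rm(a)}] For every K\"ahler form sufficiently $C^\infty$-close to $\om_0$, the class $\delta$ contains exactly one compact, connected, nonsingular, immersed SL\/ $3$-fold. It is an embedded\/ $3$-sphere.
\item[{\rm(b)}] For every K\"ahler form sufficiently $C^\infty$-close to $\om_1$, the class $\delta$ contains no nonsingular SL homology sphere, embedded or immersed.
\end{itemize}
Both statements persist under small deformations of\/ $(J,\Om)$ with\/ $\int_\delta\Om>0$.
\label{main}
\end{thm}

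Both alternatives hold on open sets, so no genericity assumption avoids them. Thus we have:

\begin{cor}
No weighted count of nonsingular SL homology spheres that gives an embedded\/ $3$-sphere nonzero weight is independent of the K\"ahler form, whatever weights it gives to immersed or multiply covered ones.
\end{cor}

The theorem also bears on the proposal of Thomas and Yau \cite{Thom,ThYa} that the existence of an SL representative of a Lagrangian is governed by a stability condition. By Moser's theorem $(M,\om_0)$ and $(M,\om_1)$ are symplectomorphic, by a map isotopic to the identity. This gives:

\begin{cor}
In almost Calabi--Yau $3$-folds, whether a Lagrangian sphere is Hamiltonian isotopic to a nonsingular SL\/ $3$-fold is not determined by the symplectic manifold, the sphere and the class $[\Om]$.
\end{cor}

We do not claim that $\om_0,\om_1$ are Ricci-flat. Nor do we exclude an invariant that counts {\it singular\/} SL 3-folds as well, as the programme of \cite{JoBr} would suggest. The theorem shows that any such invariant must give singular 3-folds nonzero weight, even for generic K\"ahler forms and in the class of a sphere.

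The mechanism behind (b) is the creation of a pair of $T^2$-cone singularities, which Joyce found in local $\U(1)$-invariant models \cite{JoU1,JoFib}. We use his equations for these models throughout. The difficulty is to control {\it all\/} SL homology spheres in a class, for {\it all\/} nearby K\"ahler forms, when there is no symmetry. To do this we study the limit of a hypothetical sequence of them as the structure tends to a $\U(1)$-invariant one. The condition $b^1=0$ forces this limit to solve Joyce's equation weakly across its singular locus. We deduce that it equals a solution chosen in advance, which has the Harvey--Lawson cone as a tangent cone. That cone has no exact smoothing, and this is a contradiction. The last fact is known; see \cite{DRG,TrZa} for the symplectic statement, and \cite{Imag,Ye} for related results on SL 3-folds.

Section \ref{s2} collects background material. In \S\ref{s3} we classify the SL cycles in an affine 3-fold with $T^2$ symmetry, and in \S\ref{s4} we perturb its K\"ahler form. The main argument is in \S\ref{s5}. Finally, \S\ref{s6} transplants the model into a quintic.

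\section{Special Lagrangian geometry}
\label{s2}

\subsection{Special Lagrangian cycles}

\begin{dfn}
By a {\it structure\/} on a 6-manifold, not necessarily compact, we mean a triple $(J,\om,\Om)$ as in \S\ref{s1}. Let $g$ be its metric, and define $\psi>0$ by $\psi^6\om^3/6=\frac i8\Om\w\bar\Om$. Then $\Re\Om$ is a calibration for $\psi^2g$. An {\it SL cycle\/} is a compactly supported integral 3-current $Y$ without boundary, calibrated by $\Re\Om$. Its {\it mass\/} is $\M(Y)=\int_Y\Re\Om$. These notions are unchanged if $\om$ is multiplied by a positive constant. Structures are compared in the $C^\infty$ topology on compact sets.
\end{dfn}

We use three facts from Geometric Measure Theory \cite{Alla,Simo}.
\begin{itemize}
\item[(G1)] {\it Monotonicity.} An SL cycle has mass between $cr^3$ and $Cr^3$ in a small ball of radius $r$ centred on its support. Here $c>0$ depends on the local geometry, and $C$ also on the total mass. For immersed SL 3-folds the lower bound holds for intrinsic balls too.
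\item[(G2)] {\it Compactness.} For a convergent sequence of structures, SL cycles of bounded mass in a fixed compact set have a subsequence converging to an SL cycle. The convergence is as currents, as varifolds, and in Hausdorff distance of supports. Densities are upper semicontinuous under it.
\item[(G3)] {\it Allard's theorem.} Wherever the limit is nonsingular with multiplicity one, the convergence is smooth and graphical.
\end{itemize}
We also use McLean's theorem \cite{McLe} in the following form \cite[\S 2]{JoFib}. An SL homology sphere $N$ deforms to an SL 3-fold for each nearby structure with $\int_N\Im\Om=0$, and the deformation is unique near $N$.

If $V$ is a vector and $V^\perp$ is its component normal to an SL 3-plane, then on that plane
\begin{equation}
(\iota_V\om)\w(\iota_V\Im\Om)=-\psi^3|V^\perp|^2\,\vol.
\label{mcl}
\end{equation}

\begin{lem}
Suppose $\U(1)$ acts preserving a structure, with moment map $\mu$. Then every SL cycle $Y$ is $\U(1)$-invariant. If\/ $\supp Y$ is connected, then $\mu$ is constant on it, and so is any smooth function whose derivative vanishes on almost all tangent planes of\/ $Y$.
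\label{inv}
\end{lem}

\begin{proof}
Let $V$ generate the action. The 3-form in \eqref{mcl} is $\pm\d(\mu\,\iota_V\Im\Om)$, so its integral over $Y$ is zero. Hence $V$ is tangent to $Y$ almost everywhere. Thus $Y$ is invariant and $\d\mu$ vanishes on its tangent planes. For any function $\phi$ with this last property, the restriction of $Y$ to $\{t<\phi<t'\}$ is an SL cycle for almost all $t,t'$. By (G1) nonzero SL cycles have mass bounded below, so $\phi$ takes finitely many values on $\supp Y$.
\end{proof}

\subsection{$\U(1)$-invariant SL 3-folds in $\C^3$}
\label{s22}

Give $\C^3$ its standard forms $\om',\Om'$, and let $\U(1)$ act by $(e^{it}z_1,e^{-it}z_2,z_3)$. Following \cite{JoU1}, write
\[
h=z_1z_2=v+iy,\qquad z_3=x+iu.
\]
Let $Z=\{z_1=z_2=0\}$ be the fixed set, and $H=\{|z_1|=|z_2|\}$ the zero set of the moment map. The quotient of $H\setminus Z$ is $Q=\{(h,z_3):h\ne0\}$.

Where $y\ne0$ put $\theta=\arg z_1-\ha\arg h$, taking $|\arg h|<\pi$, and $A=\arsinh(v/|y|)$. The 1-form $\lambda'=-u\,\d x+\ha\Im(\bar z_1\d z_1+\bar z_2\d z_2)$ is a primitive of $\om'$. On $H\cap\{y\ne0\}$ calculation gives
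\begin{equation}
\lambda'=-u\,\d x+\ha A\,\d y-\ha\d(yA),\qquad
\Im\Om'=\d\theta\w\d(v\,\d x+u\,\d y).
\label{forms}
\end{equation}
So invariant SL 3-folds in $H\setminus Z$ correspond to surfaces in $Q$ annihilating
\[
\varpi=\d x\w\d u+\frac{\d v\w\d y}{2|h|}\quad\text{and}\quad
\sigma=\d v\w\d x+\d u\w\d y.
\]
For a graph $(u,v)$ over the $(x,y)$-plane these conditions read
\begin{equation}
u_x=v_y,\qquad v_x=-2(v^2+y^2)^{1/2}u_y.
\label{joyce}
\end{equation}

The form $\sigma+i(2|h|)^{1/2}\varpi$ has square zero. It defines an almost complex structure $I$ on $Q$, compatible with the symplectic form $\d x\w\d y+\d u\w\d v$, and our surfaces are the $I$-holomorphic curves. In particular the {\it leaves\/} $\Lambda_{x,y}\subset Q$, on which $x$ and $y$ are constant, are $I$-holomorphic. We need the following.
\begin{itemize}
\item[(P)] An invariant SL integral current in $H\setminus Z$ without boundary is the preimage of a locally finite sum of $I$-holomorphic curves \cite{RiTi}. Two such curves with no common component meet in isolated points. Each has positive intersection number, which is 1 only at a transverse intersection of nonsingular points \cite{MiWh}.
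\end{itemize}

The {\it Harvey--Lawson cone\/} \cite{HaLa} is
\[
\HL=\{|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\in[0,\infty)\}.
\]
It is nonsingular away from 0, and its density at 0 is $\pi/\sqrt3<2$. The next lemma is part of the known classification of invariant cones \cite{Hask}.

\begin{lem}
A $\U(1)$-invariant SL cone in $H$, as an integral current, is a finite sum of cones of the following two kinds.
\begin{itemize}
\item[{\rm(i)}] Planes $\Pi_\alpha=\{|z_1|=|z_2|,\ z_3\in e^{i\alpha}\R,\ h\in ie^{-i\alpha}[0,\infty)\}$.
\item[{\rm(ii)}] Cones whose link projects to a closed orbit of
\begin{equation}
\dot z_3=2i\bar h,\qquad \dot h=-2i|h|\bar z_3,
\label{ode}
\end{equation}
on which\/ $e=\Re(hz_3)$ is a nonzero constant.
\end{itemize}
In case {\rm(ii)}, $\arg z_3$ is strictly monotone. If\/ $s=|z_3|^2$ is constant then the cone is $\pm\HL$. Otherwise $\arg z_3$ changes by more than $\pi$ in each period of\/ $s$.
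\label{cones}
\end{lem}

\begin{proof}
By (P) and dilation invariance the cone is nonsingular off $Z$. Its tangent plane at $\bf z$ contains $\bf z$ and $V=(iz_1,-iz_2,0)$, and so also $\overline{{\bf z}\times V}$. This last vector field induces \eqref{ode}, which preserves $e$. On the link $|h|=\ha(1-s)$, and we find
\[
\dot s^2=4\bigl(s(1-s)^2-4e^2\bigr),\qquad (\arg z_3)\dot{}=2e/s.
\]
Orbits with $e=0$ give the planes. Orbits with $e\ne0$ stay away from $Z$, and are closed because the mass is finite. If $s$ is constant then $s=\frac13$ and $hz_3$ is real, giving $\pm\HL$.

Otherwise the cubic has roots $0<s_1<s_2<s_3$ with $s_1s_2s_3=4e^2$. The change in $\arg z_3$ over a period then has modulus
\[
\int_{s_1}^{s_2}\frac{\sqrt{s_1s_2}}{s\sqrt{(s-s_1)(s_2-s)}}\sqrt{\frac{s_3}{s_3-s}}\,\d s>
\int_{s_1}^{s_2}\frac{\sqrt{s_1s_2}\,\d s}{s\sqrt{(s-s_1)(s_2-s)}}=\pi.
\]
\end{proof}

\subsection{The Harvey--Lawson cone has no exact smoothing}

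Consider properly embedded exact Lagrangians in $\C^3$ that are conical at infinity, with disjoint ends. Their Floer homology over $\Z_2$ is invariant under compactly supported Hamiltonian isotopy. By Po\'zniak \cite{Pozn}, if two of them meet cleanly in a compact connected manifold $S$, then their Floer homology is $H_*(S,\Z_2)$. This gives a short proof of a known fact \cite{DRG,TrZa}.

\begin{lem}
No properly embedded, nonsingular, exact Lagrangian in $\C^3$ agrees with\/ $\HL$ outside a ball.
\label{fill}
\end{lem}

\begin{proof}
Suppose $L$ does, and rescale so that the ball has radius $\ha$. Let $K_t$ be the Lagrangian plane $\{z_2=\bar z_1,\ \Re z_3=t\}$. Then $K_{-1}$ misses $L$, and $K_1$ meets $L$ cleanly in the circle $\{z_2=\bar z_1,\ |z_1|=z_3=1\}$.

The cone $K_0$ meets $\HL$ only at 0. So cutting off the Hamiltonian $\Im z_3$ at a large radius gives compactly supported Hamiltonian deformations of $K_0$ with the same intersections with $L$ as $K_{\pm1}$. The Floer homology of $L$ and $K_0$ is then both zero and $H_*(S^1,\Z_2)$, a contradiction.
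\end{proof}

\begin{prop}
Let\/ $(J_j,\om_j,\Om_j)$ be a convergent sequence of structures with\/ $\om_j$ exact, and let\/ $N_j$ be immersed SL homology spheres for them, converging to $Y$. Then $\HL$ with multiplicity one is not a tangent cone of\/ $Y$.
\label{noHL}
\end{prop}

\begin{proof}
Suppose it is. Using Darboux charts for $\om_j$ and passing to a subsequence, we find rescalings $N_j'$ of $N_j$ converging to $\HL$ on the ball $B_3\subset\C^3$. All densities of $\HL$ are less than 2, so by (G2) the $N_j'$ are embedded in $B_2$ for large $j$.

As $b^1(N_j)=0$, a global primitive of $\om_j$ is exact on $N_j$. Hence $N_j'\cap B_2$ is an exact Lagrangian. By (G3), on $B_2\setminus B_1$ it is the graph of a small closed 1-form over $\HL$ in a Lagrangian neighbourhood. This 1-form is exact, since both Lagrangians are. Cutting off its primitive contradicts Lemma \ref{fill}.
\end{proof}

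\section{A model with $T^2$ symmetry}
\label{s3}

\subsection{The affine 3-folds $W_c$}

Let $\C^4$ have coordinates $(a,b)=(a_1,a_2,b_1,b_2)$, and put $w=b_1b_2$. For $c\in\C$ near $\ha$ define
\[
W_c=\{a_1a_2=(w-c)(w-1)\},\qquad \Om=\frac{\d a_1\w\d b_1\w\d b_2}{a_1},\qquad W=W_{1/2}.
\]
Then $W_c$ is nonsingular and $\Om$ is a holomorphic volume form on it. Two circles act with weights $(1,-1,0,0)$ and $(0,0,1,-1)$. Their generators $V_1,V_2$ satisfy $\Om(V_1,V_2,\cdot\,)=-\d w$. By $\U(1)$ we always mean the first circle.

The function
\[
\vp=(|a|^2+|b|^4)^{1/2}+|b|^2
\]
is smooth and strictly plurisubharmonic on $\C^4\setminus\{0\}$. It is invariant under $T^2$ and under the two {\it swaps\/} $a_1\leftrightarrow a_2$ and $b_1\leftrightarrow b_2$. Both $\vp$ and $\Om$ have weight 2 under the dilations $(a,b)\mapsto(t^2a,tb)$.

Define
\[
L^c=\{(a,b)\in W_c:\ |a_1|=|a_2|,\ b_2=\bar b_1,\ w\in[0,1]\}.
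\]
For $c\notin\R$ this is an embedded 3-sphere. For $c=\ha$ it is $L=L_1\cup L_2$, where $L_1\cong S^3$ lies over $[0,\ha]$ and $L_2\cong S^1\times S^2$ lies over $[\ha,1]$. These meet in the circle $\gamma=L\cap\{w=\ha\}$. The noncompact 3-manifold
\[
K=\{(a,b)\in W:\ b_2=-\bar b_1,\ a_1,a_2\in(0,\infty)\}
\]
misses $L_2$ and meets $L_1$ transversely in one point. Orient $L_1,L_2$ by $\Re\Om$, and $K$ so that $L_1\cdot K=1$.

We now make the metric flat near $\gamma$. For a constant $k>0$ define coordinates near $\gamma$ in $W$ by
\[
z_j=\Bigl(\frac{ik}{w-1}\Bigr)^{1/2}a_j\quad(j=1,2),\qquad
z_3=-i\log b_1+\frac i2\log w\in\C/2\pi\Z.
\]
Then $\Om=k^{-1}\Om'$, and $\U(1)$ acts as in \S\ref{s22}, whose notation we adopt. We have $h=ik(w-\ha)$ and $L=\{|z_1|=|z_2|,\ u=v=0\}$. Note that $y=k(\Re w-\ha)$ is defined on all of $W$, and $x\in\R/2\pi\Z$ wherever $\Re w>0$.

By its symmetries, $\vp$ equals a pluriharmonic function plus $\alpha(|z_1|^2+|z_2|^2)+2\beta u^2$, up to terms of third order in the distance to $\gamma$. Here $\alpha,\beta>0$, and we choose $k$ so that $\alpha=\beta$. Cutting off the third order terms near $\gamma$ is a $C^2$-small change.

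We obtain a function $\vp^0$ on $\C^4\setminus\{0\}$, with the symmetries of $\vp$ and equal to $\vp$ outside a compact set. The form $\om^0=\d\d^c\vp^0$ is K\"ahler on $W_c$ for $c$ near $\ha$, and is a constant multiple of $\om'$ near $\gamma$ in $W$. Fix $y_0>0$ so that this flat region contains the part of $H$ where $|y|,|u|,|v|\le y_0$.

\subsection{Classification of SL cycles}

Reductions by $T^2$ of the following kind are standard; see for instance \cite{Gros}.

\begin{prop}
Give $W_c$ the K\"ahler form $\om^0$.
\begin{itemize}
\item[{\rm(a)}] For $c\notin\R$ near $\ha$, the sphere $L^c$ is special Lagrangian with mass $4\pi^2$. Every SL cycle with connected support is a multiple of it.
\item[{\rm(b)}] In $W$, the only SL cycle $Y$ with connected support, $\M(Y)=4\pi^2$ and\/ $Y\cdot K=1$ is $L_1+L_2$.
\end{itemize}
\label{class}
\end{prop}

\begin{proof}
Let $\mu_j=\d^c\vp^0(V_j)$ be the moment maps. By the swap symmetries, $\mu_1=0$ where $|a_1|=|a_2|$ and $\mu_2=0$ where $|b_1|=|b_2|$. So $L^c$ is Lagrangian. The formula for $\Om(V_1,V_2,\cdot\,)$ shows that it is special Lagrangian, and that the part over an interval has mass $4\pi^2$ times its length.

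Let $Y$ have connected support. By Lemma \ref{inv} it is $T^2$-invariant, and $\mu_1,\mu_2,\Im w$ are constant on it. Where $T^2$ acts freely, the level set of these three functions is a 3-manifold. By the constancy theorem $Y$ has locally constant multiplicity there.

For $w\notin\{0,c,1\}$ the fibre of $w$ is a single $(\C^*)^2$-orbit. It meets the level set in at most one $T^2$-orbit, by strict convexity of the potential. So each piece of $Y$ is a family of orbits over a horizontal interval. As $Y$ is compact, both ends of the interval correspond to non-free orbits. These occur only where $b=0$, so that $w=0$ and $\mu_2=0$, or where $a=0$, so that $w\in\{c,1\}$ and $\mu_1=0$.

For $c\notin\R$ the only possible interval is $[0,1]$, which proves (a). In (b), $Y$ meets $K$, on which $w\le0$. So some interval ends at 0, and $\mu_1=\mu_2=0$ on $Y$. Hence $Y=m_1L_1+m_2L_2$. The intersection number gives $m_1=1$, and then the mass gives $m_2=1$.
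\end{proof}

\section{Changing the K\"ahler form}
\label{s4}

\subsection{A solution of Joyce's equation}

The following is a periodic version of the Dirichlet problem solved in \cite{JoU1}. Let $S=(\R/2\pi\Z)\times[-y_0,y_0]$.

\begin{prop}
For small $\tau>0$ there is a Lipschitz function $f$ on $S$, smooth for $y\ne0$, such that\/ $u=f_y$ and\/ $v=f_x$ have the following properties.
\begin{itemize}
\item[{\rm(a)}] Equation \eqref{joyce} holds for $y\ne0$. The integrable $1$-form $-u\,\d x+\ha A\,\d y$ is closed on $S$ in the sense of distributions.
\item[{\rm(b)}] $f$ is even in $x$ and in $y$, and\/ $f(\pi-x,y)=-f(x,y)$.
\item[{\rm(c)}] $|u|,|v|\le C\tau$, and all derivatives of\/ $f$ are $O(\tau)$ on $\{|y|\ge y_0/5\}$.
\item[{\rm(d)}] $uy<0$ when $|x|<\pi/2$ and\/ $0<|y|<y_0$.
\item[{\rm(e)}] $v^2\le x^2(x^2+|y|)$ when $|x|\le\pi$ and\/ $y\ne0$.
\end{itemize}
\label{model}
\end{prop}

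\begin{proof}
For $0<\kappa\le1$ consider the regularized problem
\begin{equation}
\pd_x\arsinh\Bigl(\frac{f_x}{(y^2+\kappa^2)^{1/2}}\Bigr)+2f_{yy}=0,\qquad f(x,\pm y_0)=-\tau\cos x.
\label{reg}
\end{equation}
After modifying the nonlinearity for $|f_x|>1$, this is the Euler--Lagrange equation of a uniformly convex functional. So it has a unique smooth solution \cite{GiTr}, which satisfies (b) by uniqueness. With $q=(v^2+y^2+\kappa^2)^{1/2}$ we have
\begin{equation}
q^{-1}f_{xx}+2f_{yy}=0,\quad (q^{-1}v_x)_x+2v_{yy}=0,\quad u_{xx}+2(qu_y)_y=0,
\label{three}
\end{equation}
with $q$ replaced by its modification at first. The maximum principle gives $|f|,|v|\le\tau$, so the modification is irrelevant.

Away from $y=0$ the first equation is uniformly elliptic, independently of $\kappa$ and $\tau$. The $C^{1,\alpha}$ estimates in two variables \cite[Ch.~12]{GiTr} and Schauder theory bound all derivatives of $f$ there by multiples of $\tau$. The third equation then gives $|u|\le C\tau$ on $S$.

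On the rectangle $|x|\le\pi/2$, the function $f+\tau\cos x$ has zero boundary values and is a supersolution of the first equation in \eqref{three}. So it is nonnegative, and $u(x,y_0)\le0$. By (b), $u=0$ where $y=0$ or $x=\pm\pi/2$. Hence $u\le0$ on the upper half of the rectangle.

Next we compare $v$ with a Harvey--Lawson solution. Define $R(x,y)>0$ by $R^2=x^2+y^2R^{-2}+2\kappa$, and put $\bar v=xR$ and $\bar u=-y/R$. These describe the SL 3-fold
\[
\{|z_1|^2-2\kappa=|z_2|^2=|z_3|^2,\ z_1z_2z_3\ge0\},
\]
and $\bar v$ solves the second equation of \eqref{three}, with $q$ formed from $\bar v$ \cite[\S 4.3]{JoFib}. Since $R\ge|y|^{1/2}$, we have $0\le v\le\bar v$ on the boundary of $[0,\pi]\times[-y_0,y_0]$ when $\tau\le y_0^{1/2}$. The comparison principle for divergence form equations \cite[Th.~10.7]{GiTr} gives the same inside.

Now let $\kappa\to0$ along a subsequence. The arsinh in \eqref{reg} is dominated by the integrable function $\arsinh(\tau/|y|)$, so the limit satisfies (a), as well as (b) and (c). Part (e) holds because $R^2\le x^2+|y|$ when $\kappa=0$. For (d), note that $u_y(0,y_0)<0$ by \eqref{three}. So $u$ is not identically zero, and the strong maximum principle applies.
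\end{proof}

\subsection{The forms $\om^\tau$}

Let $\chi(y)$ be a smooth even function with $\chi=1$ for $|y|\le y_0/2$ and $\chi=0$ for $|y|\ge3y_0/4$. Define a $\U(1)$-invariant 3-manifold $X\subset W\setminus\{y=0\}$ as follows. For $|y|\ge y_0$ it equals $L$. For $0<|y|\le y_0$ it is the subset of $H$ given by $u=(\chi f)_y$ and $v=(\chi f)_x$.

\begin{lem}
There are $\U(1)$-invariant functions $\vp^\tau$, equal to $\vp^0$ outside a fixed compact set and tending smoothly to $\vp^0$ as $\tau\to0$, with the following property. The form $\om^\tau=\d\d^c\vp^\tau$ is K\"ahler on $W$, it equals $\om^0$ where $|y|\le y_0/3$, and\/ $X$ is special Lagrangian for it.
\end{lem}

\begin{proof}
By \eqref{forms}, $\Im\Om|_X=0$. The form $\om^0|_X$ is pulled back from a 2-form on $S$ of size $O(\tau)$, supported in the two annuli $y_0/2\le|y|\le3y_0/4$. Its integral over each annulus is a multiple of $\oint f_y(x,\pm y_0/2)\,\d x$, which vanishes by Proposition \ref{model}(b). So $\om^0|_X=\d\zeta$, where $\zeta=O(\tau)$ is pulled back from $S$ and supported in slightly larger annuli.

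There $X$ is totally real. So we can choose an invariant function $\phi=O(\tau)$, compactly supported in $y_0/3<|y|<y_0$ and vanishing on $X$, whose normal derivative makes $\d^c\phi|_X=-\zeta$. Extend it invariantly to $\C^4$ and put $\vp^\tau=\vp^0+\phi$.
\end{proof}

\section{Limits of SL homology spheres}
\label{s5}

Here is the local form of Theorem \ref{main}(b).

\begin{thm}
Let\/ $D\subset W$ be compact, with\/ $L\subset D$, and let\/ $\tau>0$ be sufficiently small. Suppose structures $(J_j,\om_j,\Om_j)$ on a neighbourhood of\/ $D$ converge to $(J,\om^\tau,\Om)$, with\/ $\om_j$ exact. Then there is no sequence of immersed SL homology spheres $N_j\subset D$ for these structures with\/ $N_j\cdot K=1$ and\/ $\M(N_j)\to4\pi^2$.
\label{local}
\end{thm}

The proof occupies the rest of this section. Suppose the $N_j$ exist. By (G2) we may assume that they converge to an SL cycle $Y$ for $\om^\tau$. It has connected support, $\M(Y)=4\pi^2$ and $Y\cdot K=1$.

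By (G2) and Proposition \ref{class}(b), all cycles in $D$ with these properties converge uniformly to $L_1+L_2$ as $\tau\to0$. So for small $\tau$ the support of $Y$ is Hausdorff close to $L$. By (G3), where $|y|\ge y_0/5$ the cycle $Y$ is a $C^1$-small graph over $L$ with multiplicity one.

By Lemma \ref{inv}, $Y$ is $\U(1)$-invariant and the moment map is constant on it. Near $w=1$ it is an invariant graph over $L_2$, so it contains fixed points, and the constant is zero. Hence $Y$ lies in $H$ in the {\it neck region\/} $|y|\le y_0/3$. There the metric is flat, and $|u|,|v|<y_0/2$ on $Y$.

\subsection{The limit is a graph}

Let $E$ be the set of $x_0\in\R/2\pi\Z$ for which $\supp Y$ meets $Z\cap\{x=x_0\}$.

\begin{lem}
In the neck region, away from $E\times\{0\}$ in the $(x,y)$-cylinder, $Y$ is the multiplicity one graph of a bounded smooth solution $(u_1,v_1)$ of\/ \eqref{joyce}. Its support is the closure of the part with $y\ne0$. The function $v_1$ extends continuously by zero to $E\times\{0\}$.
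\label{graph}
\end{lem}

\begin{proof}
As $Z$ has dimension 2, it carries no mass of $Y$. By (P), off $Z$ the cycle $Y$ is the preimage of a sum $\bar Y$ of $I$-holomorphic curves. No component lies in a leaf, since by unique continuation it would then reach $|u|=y_0/2$. Hence each component meets the leaves in isolated points and projects to an open set. This gives the statement about the support.

For $y\ne0$ the leaves avoid $h=0$. So $\bar Y\cdot\Lambda_{x,y}$ is constant on each of $\{y>0\}$ and $\{y<0\}$. It equals 1 for $|y|\ge y_0/5$. By (P), each leaf with $y\ne0$ therefore meets $\bar Y$ transversely in one nonsingular point.

Now suppose $\bar Y$ meets $\Lambda_{x_0,0}$ at a point $p\in Q$. By positivity every nearby leaf meets $\bar Y$ near $p$. For $y\ne0$ this uses up its whole intersection number. So the intersection at $p$ is transverse, $Y$ is a smooth graph over a neighbourhood of $(x_0,0)$, and $x_0\notin E$. If there is no such $p$, then all limit points of the graph over $(x_0,0)$ lie in $Z$. In that case $x_0\in E$ and $v_1\to0$ at $(x_0,0)$.
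\end{proof}

\subsection{The two sheets cannot separate}

So far $u_1$ could jump across $y=0$. This does happen for other SL cycles, such as unions of deformations of $L_1$ and $L_2$. We exclude it using $b^1(N_j)=0$. Write $A_1=\arsinh(v_1/|y|)$.

\begin{prop}
The $1$-form $\xi=-u_1\d x+\ha A_1\d y$ is closed across $y=0$ in the sense of distributions.
\label{slit}
\end{prop}

\begin{proof}
We work over an interval of values of $x$, and normalize so that $\om^\tau=\om'$ in the neck region. On each side of $y=0$ the form $\xi$ has a primitive $g^\pm$. This extends continuously to $y=0$, as $u_1$ is bounded and $|A_1|\le C+|\log|y||$. It is enough to show that $g^+-g^-$ is constant on $y=0$.

On the corresponding contractible region of $W$, choose primitives $\lambda_j$ of $\om_j$ converging to $\lambda'$. Since $\om_j$ is globally exact and $b^1(N_j)=0$, we have $\lambda_j|_{N_j}=\d\beta_j$ there. For small $\ep>0$ let $\Delta_j(x_0,\ep)$ be the difference between the values of $\beta_j$ at two points of $N_j$ that converge to points of $Y$ over $(x_0,\ep)$ and $(x_0,-\ep)$. We claim that
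\begin{equation}
\lim_{\ep\to0}\ \limsup_{j\to\infty}|\Delta_j(x_0,\ep)|=0\quad\text{for every }x_0.
\label{claim}
\end{equation}

This suffices. By (G3) and \eqref{forms}, $\d\beta_j$ converges to $\xi-\ha\d(yA_1)$ on compact subsets of each side. Also $yA_1\to0$ as $y\to0$. So after passing to a subsequence and adjusting $g^+$ by a constant, \eqref{claim} gives $g^+=g^-$ on $y=0$.

For $x_0\notin E$ the claim follows from (G3). Let $x_0\in E$.

\smallskip\noindent{\it Step 1: a path joining the sheets.} Choose regular values $x_j\to x_0$ of $x$ on $N_j\cap\{y\ge-2\ep\}$. For large $j$, the set
\[
\Sigma=N_j\cap\{x=x_j,\ y\ge-\ep\}
\]
is a compact surface. By (G3) it meets each of $\{y=\pm\ep\}$ in one circle $c_\pm$, and $\pd\Sigma=c_-$.

Suppose the component containing $c_+$ did not contain $c_-$. It would then be a closed two-sided surface in $N_j$. It would meet transversely, and exactly once, a loop in $N_j\cap\{y=\ep\}$ along which $x$ runs once round $\R/2\pi\Z$. This contradicts $b^1(N_j)=0$. Hence there is a path $\Gamma$ in $\Sigma\cap\{|y|\le\ep\}$ from $c_+$ to $c_-$.

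\smallskip\noindent{\it Step 2: shortening the path.} Fix a small $\rho>0$. Let $\ell$ be the segment $\{z_1=z_2=0,\ x=x_0,\ |u|\le y_0\}$. Since $v_1\to0$ at $(x_0,0)$, the path $\Gamma$ lies within distance $\rho$ of $\ell$ if $\ep$ is small and then $j$ is large.

The $3\rho$-neighbourhood of $\ell$ is covered by $C/\rho$ balls of radius $4\rho$. So by (G1) it contains volume at most $C\rho^2$ of $N_j$. Take a maximal set of points of $\Gamma$ whose intrinsic distances in $N_j$ are at least $2\rho$. The intrinsic $\rho$-balls about them are disjoint, and each has volume at least $c\rho^3$. So there are at most $C/\rho$ points.

Joining these points, we connect the ends of $\Gamma$ by a path $\Gamma'$ in $N_j$ of length at most $C$, within distance $C\rho$ of $\ell$. Here $C$ is independent of $\rho,\ep$ and $j$.

\smallskip\noindent{\it Step 3: the estimate.} Along $\Gamma'$ both the function $(x-x_0)u$ and the 1-form
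\[
\lambda'+\d\bigl((x-x_0)u\bigr)=(x-x_0)\,\d u+\ha\Im(\bar z_1\d z_1+\bar z_2\d z_2)
\]
are $O(\rho)$. So $|\int_{\Gamma'}\lambda_j|\le C\rho+o(1)$ as $j\to\infty$. The oscillation of $\beta_j$ on $c_\pm$ tends to zero, because $\lambda'$ vanishes on $\U(1)$-orbits in $H$. As $\rho$ was arbitrary, \eqref{claim} follows.
\end{proof}

\subsection{Uniqueness}

Write $(u_0,v_0)$ for the solution in Proposition \ref{model}, and $A_0=\arsinh(v_0/|y|)$.

\begin{prop}
If\/ $\tau$ is small then $(u_1,v_1)=(u_0,v_0)$ for $0<|y|\le y_0/3$.
\label{uniq}
\end{prop}

\begin{proof}
Cut $L_1$ and $L_2$ open along $\gamma$, and glue the resulting solid tori using the coordinates $(x,\theta)$ on their boundaries. This gives a closed 3-manifold $P\cong S^3$, with coordinates $(\theta,x,y)$ in the neck region.

Choose a tubular neighbourhood of $L\cap\{|y|\ge y_0/4\}$. We arrange that for $|y|\le y_0/3$ its projection is $(\theta,x,y)$ and its linear fibre coordinates are $(u,v,|z_1|^2-|z_2|^2)$. Then $X$ and $Y\cap\{y\ne0\}$ are parametrized as graphs by maps $F_0,F_1:P\setminus\{y=0\}\to W$. Let $F_t$ be the fibrewise linear interpolation, with velocity $V$, and put
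\[
{\bf a}=\int_0^1F_t^*(\iota_V\om^\tau)\,\d t,\qquad
{\bf b}=\int_0^1F_t^*(\iota_V\Im\Om)\,\d t.
\]
These forms are closed for $y\ne0$, as $X$ and $Y$ are special Lagrangian.

Write $\delta u=u_1-u_0$, and similarly $\delta v$ and $\delta A$. In the neck region \eqref{forms} gives, up to positive constant factors,
\begin{gather*}
{\bf a}=-\delta u\,\d x+\ha\delta A\,\d y,\qquad
{\bf b}=-\d\theta\w(\delta v\,\d x+\delta u\,\d y),\\
{\bf a}\w{\bf b}=-\bigl((\delta u)^2+\ha\,\delta A\,\delta v\bigr)\,\d\theta\w\d x\w\d y.
\end{gather*}

The form $\bf a$ lies in $L^2$, and is weakly closed on $P$ by Propositions \ref{model}(a) and \ref{slit}. The form $\bf b$ is bounded. It is weakly closed on $P$ because $v_0\,\d x+u_0\,\d y=\d f$ and $v_1$ is continuous. Since $H^1(P,\R)=0$, it follows that $\int_P{\bf a}\w{\bf b}=0$.

In the neck region $\delta A\,\delta v\ge0$, as $A$ is increasing in $v$. Outside it, all the $F_t$ tend to the inclusion of $L$ in $C^1$ as $\tau\to0$, and $V$ is uniformly transverse to $L$. So for small $\tau$, \eqref{mcl} gives ${\bf a}\w{\bf b}\le-c|V|^2\vol$ there, with $c>0$. Thus ${\bf a}\w{\bf b}\le0$ everywhere, and hence it vanishes. This forces $\delta u=\delta v=0$.
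\end{proof}

\subsection{The tangent cone}

We now write $(u,v)$ for this common solution, which has all the properties in Proposition \ref{model}.

\begin{prop}
The origin $z_1=z_2=z_3=0$ lies in $\supp Y$, and\/ $\HL$ with multiplicity one is a tangent cone to $Y$ there.
\label{tc}
\end{prop}

\begin{proof}
By Proposition \ref{model}(a), $\int\phi(x)u(x,y)\,\d x$ is continuous in $y$ for each smooth $\phi$. It is odd in $y$, so it tends to zero as $y\to0$. With (d), this shows that $u(\cdot,y)\to0$ in $L^1$ near $x=0$. With (e), it follows that the origin lies in $\supp Y$.

Let $C$ be a tangent cone there. It is a $\U(1)$-invariant SL cone in $H$, with the following properties.
\begin{itemize}
\item[(1)] $uy\le0$ and $v^2\le x^2(x^2+|y|)$ on its support, since these inequalities are invariant under dilation.
\item[(2)] It is preserved by $(h,z_3)\mapsto(-h,-z_3)$, by Proposition \ref{model}(b).
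\item[(3)] Its quotient has total intersection number at most 1 with each of $\Lambda_{0,1}$ and $\Lambda_{0,-1}$. This holds because local intersection numbers persist under convergence, and $Y$ is a graph.
\end{itemize}

Apply Lemma \ref{cones}. A plane $\Pi_\alpha$ with $\cos\alpha=0$ violates the second inequality in (1). If $\cos\alpha$ and $\sin\alpha$ are both nonzero, it violates the first. So the only planes that can occur are $\Pi_0$ and $\Pi_\pi$.

\smallskip\noindent{\it Case 1: some tangent cone has a component of kind\/ {\rm(ii)}.} Let $\arg z_3$ wind $n$ times along its closed orbit. Then $x$ vanishes at $2n$ points of the orbit. At each of these $y\ne0$, as $e=xv-uy\ne0$. By (3) we have $n=1$, the multiplicity is one, and there is no other component.

The involution in (2) commutes with \eqref{ode} and has no fixed points. So it acts on the orbit as translation by half the period. During this time $\arg z_3$ changes by exactly $\pi$. Since the involution preserves $s$, half the period is a period of $s$. By Lemma \ref{cones}, $s$ must be constant, and $C=\pm\HL$. The sign is $+$ by (1).

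\smallskip\noindent{\it Case 2: no tangent cone has such a component.} Then by (2) and (3) every tangent cone is $\Pi_0+\Pi_\pi$. By (G3), the dilates $r^{-1}Y$ converge smoothly to $\Pi_0$ near compact subsets of $\Pi_0\setminus Z$ as $r\to0$. Put $m(r)=-u(0,r^2)$, which is positive by (d). The convergence shows that $m(r)=o(r)$.

Now $-u=-\Im z_3$ is harmonic on the minimal submanifold $Y\cap\{y>0\}$, and positive near the origin. Let $r_i\to0$, and transfer $-u/m(r_i)$ to $r_i^{-1}Y$. By Harnack's inequality, a subsequence converges to a positive $\U(1)$-invariant harmonic function on $\Pi_0\setminus Z$, which is $\R^3$ minus a line.

Such a function extends superharmonically across the line. So it is a constant plus the Newtonian potential of a positive measure on the line. It is therefore nonincreasing along rays perpendicular to the line. Hence
\[
\liminf_{r\to0}m(r/2)/m(r)\ge1.
\]
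This gives $m(2^{-i})\ge c\,2^{-i/2}$ for some $c>0$, contradicting $m(r)=o(r)$. So Case 2 does not occur.
\end{proof}

Propositions \ref{tc} and \ref{noHL} contradict each other. This proves Theorem \ref{local}.

\section{Compact examples}
\label{s6}

\subsection{Confining SL 3-folds to the model}

We need to know that SL 3-folds in the class $\delta$ cannot lie elsewhere in the compact 3-fold. To arrange this we close up $K$ to a compact cycle, which they must meet. Define
\[
F_{c,\eta}=a_1a_2-\eta(a_1^3+a_2^3)-(w-c)(w-1),\qquad V_{c,\eta}=\{F_{c,\eta}=0\}.
\]
The nonsingular part of $V_{c,\eta}$ carries the volume form $\d a_1\w\d b_1\w\d b_2/(\pd F_{c,\eta}/\pd a_2)$. We give it a K\"ahler form equal to $\d\d^c\vp$ outside the fixed compact set in which $\vp$ was modified. We identify compact parts of $C^\infty$-close hypersurfaces by normal projection.

\begin{lem}
There is $R_1>0$ such that the following holds for all\/ $c$ near $\ha$ and all small\/ $\eta>0$.
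\begin{itemize}
\item[{\rm(a)}] The nonsingular part of\/ $V_{c,\eta}$ contains a compact oriented\/ $3$-manifold\/ $T$, which tends to $K$ on compact sets as $(c,\eta)\to(\ha,0)$.
\item[{\rm(b)}] Every compact connected immersed SL\/ $3$-fold of mass at most\/ $4\pi^2+1$ that meets $T$ lies in $\{\vp<R_1^2\}$.
\end{itemize}
For fixed\/ $c,\eta$, part\/ {\rm(b)} remains true in any $3$-fold containing a compact neighbourhood of\/ $T\cup\{\vp\le R_1^2\}$ with a sufficiently close structure.
\label{confine}
\end{lem}

\begin{proof}
For $c=\ha$ let $T$ be the subset of $V_{c,\eta}$ where $b_2=-\bar b_1$ and $a_1,a_2>0$. It is given by
\[
a_1a_2-\eta(a_1^3+a_2^3)=(|b_1|^2+\ha)(|b_1|^2+1).
\]
The left hand side has a single critical point in the open quadrant, a maximum with value $1/(27\eta^2)$. So for small $\eta$, $T$ is a compact oriented 3-manifold. On it $a_j\le1/\eta$ and $|b_1|^4\le a_1a_2$, so $\eta\vp$ is bounded.

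Near a point of $T$ with $\vp=R^2$, dilate by $R^{-1}$. The equation of the hypersurface becomes
\begin{equation}
a_1a_2-\eta R^2(a_1^3+a_2^3)=(w-cR^{-2})(w-R^{-2}).
\label{resc}
\end{equation}
We claim that its gradient at the dilated point is bounded below, uniformly in $R$ and $\eta$. For bounded $R$ this holds because $W$ is nonsingular. As $R\to\infty$ the limit points have $\vp=1$ and $b_2=-\bar b_1$, and lie on $a_1a_2-\eta'(a_1^3+a_2^3)=w^2$ for some $\eta'\ge0$. If $b\ne0$ there, then the $b$-derivatives do not vanish. If $b=0$ then $a\ne0$, and the plane curve $a_1a_2=\eta'(a_1^3+a_2^3)$ is nonsingular away from the origin. This proves the claim.

So normal projection in the dilated pictures carries $T$ into $V_{c,\eta}$, for $c$ in a neighbourhood of $\ha$ independent of $\eta$. This gives (a). Moreover $\Om$ has weight 2. So by (G1) an SL 3-fold through a point of $T$ with $\vp=R^2$ large has mass at least $c_1R^2$. Fix $R_0$, beyond the region where $\vp$ was modified, with $c_1R_0^2>4\pi^2+2$. Then the 3-folds in (b) meet $\{\vp<R_0^2\}$.

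Next we show that a connected SL 3-fold in $W$ crossing a shell $\{R^2\le\vp\le4R^2\}$, with $R\ge R_0$, has mass at least $c_2>0$ in it, where $c_2$ is independent of $R$. Dilate to \eqref{resc} with $\eta=0$ and $c=\ha$. Write its right hand side as $p(w)$, and let $d$ be the norm of the gradient of the equation. On the hypersurface $|a|^2\ge2|p|$ and $(p')^2-4p=\frac14R^{-4}$. Also $|b|$ is bounded below on the shell where $|a|$ is small. Hence $d\ge c_3R^{-2}$.

Near each point the hypersurface has bounded geometry at the scale $d$, and $\psi^3$ is comparable to $d^{-1}$. So by (G1) an SL 3-fold through that point has mass at least $c_4d^2$ in a ball of radius $c_5d$. Along a path crossing the shell we can choose disjoint such balls whose radii have sum bounded below. The total mass in them is at least $c_6R^{-2}$. Undoing the dilation multiplies mass by $R^2$, which proves the assertion.

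Choose $n$ with $nc_2>4\pi^2+2$, and put $R_1=2^nR_0$. The estimates on these $n$ shells involve only a compact set, so they persist for $(c,\eta)$ near $(\ha,0)$. This proves (b). For fixed $c,\eta$, all the estimates are applications of (G1) on a compact set, which gives the last statement.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $D=W\cap\{\vp\le2R_1^2\}$, and fix $\tau$ as in Theorem \ref{local}. That theorem gives a neighbourhood ${\cal U}_1$ of $(J,\om^\tau,\Om)$, among structures near $D$, and $\ep_1>0$ with the following property. No structure in ${\cal U}_1$ with exact K\"ahler form has an immersed SL homology sphere $N\subset D$ with $N\cdot K=1$ and $|\M(N)-4\pi^2|<\ep_1$.

Choose $c\notin\R$ so close to $\ha$ that $(W_c,\d\d^c\vp^\tau,\Om)$ lies in ${\cal U}_1$, and that Proposition \ref{class}(a) and Lemma \ref{confine} apply. By Proposition \ref{class}(a), (G2), (G3) and McLean's theorem, there are a neighbourhood ${\cal U}_0$ of $(W_c,\om^0,\Om)$ and $\ep_0>0$ with the following property. Each structure in ${\cal U}_0$ with $\int_{L^c}\Im\Om=0$ has exactly one compact connected immersed SL 3-fold in $D$ with mass within $\ep_0$ of $4\pi^2$. It is a small deformation of $L^c$.

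Now fix a small $\eta>0$. Let $G$ be a polynomial of degree 5 defining a nonsingular quintic in $\C{\mathbb P}^4$, and let $M$ be the projective closure of $\{F_{c,\eta}+\ep G=0\}$. This is a nonsingular quintic for all small $\ep\ne0$. Its residue form $\Om$ is a holomorphic volume form. As $\ep\to0$, the pair $(M,\Om)$ converges to $V_{c,\eta}$ with its volume form, near any compact set of nonsingular points.

To define the K\"ahler forms, choose a ball $B\subset\C^4$ containing a neighbourhood of $T$ and $D$, and a constant $C$ with $C>\log(1+|z|^2)+1$ on $B$. Choose a larger ball $B'$ with $\log(1+|z|^2)>C+2$ on $\pd B'$. Then choose $t>0$ with $t|\vp^0|,t|\vp^\tau|<\ha$ on $B'$.

On $M\cap B'$ take the regularized maximum of $\log(1+|z|^2)$ with $t\vp^0+C$, and with $t\vp^\tau+C$ respectively. Extended by the Fubini--Study form, these give K\"ahler forms $\om_0,\om_1$ on $M$ in the hyperplane class. On $M\cap B$ they equal $t\,\d\d^c\vp^0$ and $t\,\d\d^c\vp^\tau$. As $b^2(M)=1$, every K\"ahler form on $M$ is exact on $M\cap\C^4$.

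Let $\delta\in H_3(M,\Z)$ be the class of the sphere $L^c$, carried into $M$. Then $\delta\cdot T=L^c\cdot K=1$, so $\delta$ is primitive. Also $\int_\delta\Om\to4\pi^2$ as $\eta,\ep\to0$. Multiply $\Om$ by the unit complex number near 1 that makes $\int_\delta\Om$ positive.

If $\eta$ and then $\ep$ are small enough, the structure $(J,t^{-1}\om_i,\Om)$ restricts to an element of ${\cal U}_i$ for $i=0,1$, and Lemma \ref{confine} applies to it. Also $|\int_\delta\Om-4\pi^2|<\min(\ep_0,\ep_1,1)$. All these conditions are open in $(J,\om,\Om)$.

Take any structure close to one of these two, with $\int_\delta\Om>0$. Let $N$ be a compact connected immersed SL 3-fold for it in the class $\delta$. Then $N\cdot T=1$, so $N$ meets $T$, and $\M(N)=\int_\delta\Om$. By Lemma \ref{confine}, $N$ lies in $D$, and so $N\cdot K=N\cdot T=1$. The defining properties of ${\cal U}_0$ and ${\cal U}_1$ now give parts (a) and (b), and their persistence under deformation. \hfill$\square$

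\end{document}
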